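\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\title{Finite simple Lie algebras have a bounded number of generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{cor}{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\gtn}{\mathfrak{n}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}

\begin{abstract}
We prove that every finite-dimensional simple Lie algebra over a finite field is generated by at most $288$ elements. No classification theorem is used, and characteristics $2$ and $3$ are included. The same bound then follows over every perfect field. The proof rests on a study of idempotents in the associative envelopes of a chain of subalgebras.
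\end{abstract}

\maketitle

\section*{Introduction}

Every finite simple group has a generating pair \cite{Steinberg,AG}, and the proof of this fact runs through the classification. The corresponding problem for simple Lie algebras was raised in \cite[Question 2.3]{GKPS}; see also \cite[Problem 5]{PS}. The closest analogues of finite simple groups are the simple Lie algebras over finite fields. In characteristics $2$ and $3$ these are not classified, and the first question is whether the number of generators is bounded at all.

Two generators suffice in characteristic $0$ \cite{Kuranishi}. Using the classification, Bois \cite{Bois1} proved the same over algebraically closed fields of characteristic $p>3$, and deduced it for central simple algebras over infinite fields of such characteristic. In \cite{Bois2} he showed that, in the graded Cartan types $S$, $H$ and $K$, one cannot always prescribe one of the two generators. Over finite fields, Cantor, Jezernik and Zozaya \cite{CJZ} proved that $\mathfrak{psl}_n$ is $2$-generated unless $(n,p)=(3,3)$ or $(4,2)$, where three generators are needed. Choudhary, Kishnani and Singh \cite{CKS} treated the other split simple Chevalley algebras in odd characteristic. These results concern known families of algebras. We prove a bound for all of them, known or not.

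\begin{thm}
Let $L$ be a finite-dimensional simple Lie algebra over a finite field or, more generally, over a perfect field. Then $L$ is generated by at most $288$ elements. In particular, every finite simple Lie ring is generated by at most $288$ elements.
\end{thm}

We have not tried to optimise the constant, and we do not know whether it can be lowered to $3$. The theorem gives a uniform bound for the bracket width of finite-dimensional simple Lie algebras over all fields. It also shows that there are at most $q^{288n^2}$ simple Lie algebras of dimension $n$ over $\FF_q$.

Over a field such as $\FF_2$, density arguments are not available. Instead we climb from a line to $L$ through a chain of subalgebras $A_0\subset A_1\subset\cdots$, adjoining at most four elements at each step. The chain may be very long. However, each element adjoined to $A_h$ lies in the image of a primitive idempotent of the associative algebra generated by $\ad A_h$. If the relative ranks of all these idempotents add up to at most $d$, then all the adjoined elements can be recovered from $A_0$ and $d$ elements of $L$. This way of storing many generators in a few is analogous to the use of matrix units in the generator problem for $\mathrm{II}_1$ factors \cite{Shen}.

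Our chain is built so that the relative ranks at step $h$ are $O(1/h)$. This just fails to be summable, and the chain $\mathfrak{sl}_2\subset\mathfrak{sl}_3\subset\cdots$ shows that such slow decay is to be expected. In that example, though, the natural module of each term is reducible over the previous term, and this makes the sum telescope. The following result shows that slow decay is essentially always accompanied by reducibility.

\begin{prop}
Over an algebraically closed field of characteristic $p>0$, let $B\subseteq\gl(V)$ be an irreducible Lie algebra and $X$ a composition factor of the $B$-module $\gl(V)$. If $\dim V,\dim X\le n$, where $n\ge 2^{119}$, then the image of $B$ in $\gl(X)$ has dimension less than $n^{33/17}$.
\end{prop}

Section \ref{prelim} contains the criterion for bounded generation and the proof of this proposition. In Section \ref{main} we construct the chain, estimate the ranks, and deduce the theorem and its consequences.

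All algebras and modules are finite-dimensional, and simple Lie algebras are non-abelian. We write $\rho_W$ for the representation on a module $W$, and $\langle\,\cdots\rangle$ for a generated Lie subalgebra.

\section{Preliminaries}\label{prelim}

\subsection{A criterion for bounded generation}

\subsubsection{}\label{notation}
Let $L$ be a Lie algebra over a finite field $k$. A bar denotes extension of scalars to an algebraic closure $\bar k$. For a subalgebra $A\subseteq L$, let $E(A)\subseteq\End_k(L)$ be the unital associative algebra generated by $\ad A$. The simple $E(A)$-modules are the composition factors of the $A$-module $L$. The composition factors of the $\bar A$-module $\bar L$ will be called the \emph{constituents of $A$}.

Let $e\in E(A)$ be a primitive idempotent. Then $E(A)e$ has a unique simple quotient $W(e)$, whose endomorphism ring is a finite field by Wedderburn's theorem. Hence $\overline{W(e)}$ is a direct sum of pairwise non-isomorphic, Galois conjugate constituents of $A$. We call them the \emph{constituents of $e$}, and denote their common dimension by $d(e)$. The idempotent $e$ has rank $1$ on each of them, and annihilates the other constituents of $A$. Thus, for an $\overline{E(A)}$-module $W$, the rank $\rk(e|W)$ is the number of composition factors of $W$ which are constituents of $e$. In particular,
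\begin{equation}\label{rankbound}
\rk(e|W)\le \dim W/d(e).
\end{equation}

\subsubsection{}\label{criterion}
The criterion reads as follows.

\begin{prop}
Let $A_0\subseteq\cdots\subseteq A_r=L$ be subalgebras. Suppose that, for each $h<r$, the algebra $A_{h+1}$ is generated by $A_h$ and finitely many elements $v_{h,a}\in e_{h,a}L$, where the $e_{h,a}$ are idempotents of $E(A_h)$. Let $d$ be an integer such that
\begin{equation}\label{load}
\sum_{h\le i}\sum_a\rk(e_{h,a}|W)\le d\,\dim W
\end{equation}
for all $i<r$ and all constituents $W$ of $A_i$. Then $L$ is generated by $A_0$ and $d$ further elements.
\end{prop}

\begin{proof}
Write $E_i=E(A_i)$. By induction on $i<r$ we construct split injections of left $E_i$-modules
\[
\varphi_i:\bigoplus_{h\le i}\bigoplus_a E_ie_{h,a}\longrightarrow E_i^{\,d}
\]
such that the row $u_{h,a}=\varphi_i(e_{h,a})$ lies in $E_h^{\,d}$ and does not depend on $i\ge h$.

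Tensoring $\varphi_{i-1}$ with $E_i$ over $E_{i-1}$ gives a split injection on the summands with $h<i$. Let $Q$ be a complement of its image; for $i=0$ take $Q=E_0^{\,d}$. By (\ref{load}), every simple $E_i$-module $W$ satisfies
\[
\dim\Hom_{E_i}(Q,W)=d\dim W-\sum_{h<i}\sum_a\rk(e_{h,a}|W)\ge\sum_a\rk(e_{i,a}|W).
\]
The last sum is $\dim\Hom_{E_i}(\bigoplus_aE_ie_{i,a},W)$. So each indecomposable projective module occurs in $Q$ at least as often as in $\bigoplus_aE_ie_{i,a}$. The latter module is therefore isomorphic to a direct summand of $Q$, which gives $\varphi_i$.

Applying $\Hom_{E_{r-1}}(-,L)$ to $\varphi_{r-1}$, we see that the map
\[
L^d\longrightarrow\bigoplus_{h,a}e_{h,a}L,\qquad z\longmapsto(u_{h,a}\cdot z)_{h,a},
\]
is surjective. Choose $z=(z_1,\dots,z_d)$ with $u_{h,a}\cdot z=v_{h,a}$ for all $h,a$. If $\langle A_0,z_1,\dots,z_d\rangle$ contains $A_h$, then it is stable under $E_h$, so it contains the $v_{h,a}$, and hence $A_{h+1}$. By induction it equals $L$.
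\end{proof}

\subsection{Small composition factors of $\gl(V)$}

In this subsection the ground field is algebraically closed of characteristic $p>0$. If a Lie algebra $B$ acts on a module containing a subset $U$, we write $B_U$ for the annihilator of $U$ in $B$.

\subsubsection{}\label{semistable}
The first lemma is an infinitesimal version of the familiar principle that a maximal destabilising subobject is preserved by all symmetries.

\begin{lemma}
Let $X$ be a simple $B$-module. For every subspace $U\subseteq X$,
\[
\dim B/B_U\ge\frac{\dim\rho_X(B)}{\dim X}\,\dim U.
\]
\end{lemma}

\begin{proof}
We may assume $B\subseteq\gl(X)$. Put $g(U)=\dim B_U+\frac{\dim B}{\dim X}\dim U$. Since $g(0)=g(X)=\dim B$, it suffices to show that $g$ attains its maximum at a submodule. Among the subspaces maximising $g$, let $U$ have the largest dimension. For $y\in B$ set
\begin{align*}
U_1&=\{u\in U : yu\in U\},& U_2&=U+yU,\\
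B_1&=\{b\in B_U : [y,b]\in B_U\},& B_2&=B_U+[y,B_U].
\end{align*}
Then $\dim U_1+\dim U_2=2\dim U$ and $\dim B_1+\dim B_2=2\dim B_U$. Moreover $B_1U_2=0$ and $B_2U_1=0$. Hence $g(U_1)+g(U_2)\ge2g(U)$. So $U_2$ also maximises $g$, and $yU\subseteq U$.
\end{proof}

\subsubsection{}\label{edges}
We also need the edge-isoperimetric inequality, with its standard entropy proof.

\begin{lemma}
Let $\Delta$ be a non-empty finite subset of an $\FF_p$-vector space, and let $\alpha_1,\dots,\alpha_m$ be linearly independent vectors. Then
\[
\sum_{i=1}^m|\Delta\cap(\Delta-\alpha_i)|\le|\Delta|\log_2|\Delta|.
\]
\end{lemma}

\begin{proof}
We may assume that the space is finite-dimensional. Extend the $\alpha_i$ to a basis, and let $\lambda_j$ be the coordinates of a uniformly random $\lambda\in\Delta$. The chain rule for entropy gives
\[
\log_2|\Delta|\ge\sum_{i\le m}H(\lambda_i\mid\lambda_j,\ j\ne i).
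\]
The $i$-th term is the mean of $\log_2|\Delta\cap(\lambda+\FF_p\alpha_i)|$, so it is at least the probability that $\lambda+\alpha_i\in\Delta$.
\end{proof}

\subsubsection{}\label{rigidity}
We can now prove the proposition stated in the introduction.

\begin{prop}
Let $n\ge2^{119}$ be a real number, $B\subseteq\gl(V)$ an irreducible Lie algebra, and $X$ a composition factor of the $B$-module $\gl(V)$. If $\dim V\le n$ and $\dim X\le n$, then $\dim\rho_X(B)<n^{33/17}$.
\end{prop}

\begin{proof}
Write $n=t^{17}$. Then $t\ge128$ and $\log_2n\le t$. Suppose that $\dim\rho_X(B)\ge t^{33}$; in particular $\dim V,\dim X\ge t^{16}$. Replacing $B$ by its closure under $p$-th powers does not change the submodules of $\gl(V)$. So we may assume that $B$ is restricted and that $X$ is a restricted module. Lemma \ref{semistable} gives
\begin{equation}\label{expand}
\dim B/B_U\ge t^{16}\dim U\qquad\text{for all subspaces }U\subseteq X.
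\end{equation}
If $U$ is stable under a subalgebra $C$, then $\dim B/B_U\le\codim_BC+(\dim U)^2$. Hence, for a $C$-stable subspace $U\subseteq X$,
\begin{equation}\label{gap}
\dim U\le t^{16}/2\quad\Longrightarrow\quad\dim U\le2t^{-16}\codim_BC.
\end{equation}

\smallskip\noindent
\emph{Step 1: $B$ has an ideal $J$ with $JX\neq0$ which is spanned by elements of rank at most $t^4$ on $V$.}

Let $T$ be a maximal torus of $B$, and let $V=\bigoplus V^\lambda$ and $B=\bigoplus B^\alpha$ be the weight decompositions. Put $\Delta_j=\{\lambda:\dim V^\lambda\ge j\}$ for $j\geq 1$, so that $\sum_j|\Delta_j|=\dim V$. Every element of $B^\alpha$ has rank at most
\[
r(\alpha)=\sum_\lambda\min(\dim V^\lambda,\dim V^{\lambda+\alpha})=\sum_j|\Delta_j\cap(\Delta_j-\alpha)|.
\]
Let $\Lambda\subseteq T^*$ be the $\FF_p$-span of those $\alpha$ with $r(\alpha)>t^4/2$, and let $m=\dim_{\FF_p}\Lambda$. Applying Lemma \ref{edges} to a basis of $\Lambda$ consisting of such elements, we get $mt^4/2\le n\log_2n\le t^{18}$. Thus $m\le2t^{14}$.

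Put $G=\sum_{\alpha\notin\Lambda}B^\alpha$ and $J=G+[G,G]$. Since $[B^\alpha,G]\subseteq G$ for $\alpha\in\Lambda$, we have $[B,G]\subseteq J$, and so $J$ is an ideal. It is spanned by elements of rank at most $t^4$.

Suppose that $JX=0$. Then $\bigcap_{\alpha\in\Lambda}\ker\alpha\subseteq T$ acts on $X$ by scalars, by Schur's lemma, so $\dim\rho_X(T)\le m+1$. Choose at most $m+1$ weight vectors of $X$ whose weights have the same linear span as all the weights of $X$. Their annihilator $C$ is a $T$-stable restricted subalgebra, with
\[
\codim_BC\le(m+1)t^{17}<t^{32}/8\qquad\text{and}\qquad(T\cap C)X=0.
\]
For $x\in C\cap B^\alpha$, the semisimple part of $x^p$ lies in $C$ and commutes with $T$. It therefore lies in $T\cap C$, and so $\rho_X(x)$ is nilpotent. By Jacobson's theorem on weakly closed sets of nilpotent operators \cite[Chapter II, \S2]{Jacobson}, $C$ stabilises a complete flag in $X$. The member of dimension $\lfloor t^{16}/2\rfloor$ contradicts (\ref{gap}).

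\smallskip\noindent
\emph{Step 2: an extremal pair.}

Write $X=M/M'$ with submodules $M'\subset M\subseteq\gl(V)=V\otimes V^*$, and let $\pi:M\to X$ be the projection. By Step 1 there is a commutator $w\in M\smallsetminus M'$ of rank $s\le2t^4$, say $w=\sum_{i=1}^su_i^0\otimes\phi_i^0$. Let $Z=(V\oplus V^*)^s$, so that $\dim Z\le t^{22}$, and put $\xi_0=(u_i^0,\phi_i^0)_i\in Z$. Define a $B$-equivariant bilinear map $\beta:Z\times Z\to\gl(V)$ by
\[
\beta\big((u_i,\phi_i)_i,(v_i,\psi_i)_i\big)=\sum_i(u_i\otimes\psi_i+v_i\otimes\phi_i).
\]
Then $[b,w]=\beta(\xi_0,b\xi_0)$ for all $b\in B$. Whenever $\beta(\xi_0,\eta)\in M$, put $f(\eta)=\pi\beta(\xi_0,\eta)$.

Call a pair $(C,Y)$ \emph{admissible} if $C$ is a subalgebra of $B_{\xi_0}$, $Y$ is a $C$-submodule of $Z$, $\beta(\xi_0,Y)\subseteq M$, and $\dim f(Y)>t^{16}/2$. The map $f:Y\to X$ is then $C$-equivariant. The pair $(B_{\xi_0},B\xi_0)$ is admissible, by (\ref{expand}) applied to the line through $\pi(w)$. Fix an admissible pair $(C,Y)$ minimising
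\[
\codim_BC+t^9\dim Y.
\]
Comparison with the previous pair gives $\codim_BC\le t^{22}+t^{31}$.

Call a subalgebra $C'\subseteq C$ \emph{close} if $\dim C/C'\le t^{24}$. Then $\codim_BC'\le2t^{31}$. The annihilator in $C$ of at most $t^2$ vectors of $Z$ is close. We claim that a subspace $Y'\subseteq Y$ stable under a close subalgebra $C'$ is of one of the following two types:
\begin{itemize}
\item[(I)] $\dim f(Y')>t^{16}/2$ and $\dim Y/Y'\le t^{15}$;
\item[(II)] $\dim f(Y')\le4t^{15}$ and $\dim Y/Y'>t^{16}/4$.
\end{itemize}
Indeed, if $\dim f(Y')>t^{16}/2$, then $(C',Y')$ is admissible, and minimality gives $t^9\dim Y/Y'\le t^{24}$. Otherwise (\ref{gap}) gives $\dim f(Y')\le4t^{15}$, and then $\dim Y/Y'\ge\dim f(Y)-\dim f(Y')>t^{16}/4$. In particular,
\begin{equation}\label{typeI}
\text{such a subspace $Y'$ is of type (I) whenever }\dim Y/Y'\le2t^{15}.
\end{equation}

\smallskip\noindent
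\emph{Step 3: the $J$-module $Z$ has a non-zero subquotient of dimension at most $4t$.}

For $N\in\{M,M'\}$ and $\xi\in Z$, the subspace
\[
Y(\xi,N)=\{\eta\in Y:\beta(\xi,\eta)\in N\}
\]
is stable under the close subalgebra $C\cap B_\xi$. Let $Z(N)$ be the set of $\xi$ for which it is of type (I). By (\ref{typeI}), $Z(N)$ is a linear subspace of $Z$. If $x\in J$ has rank at most $t^4$ on $V$, then it has rank at most $4t^8$ on $Z$, and
\[
Y(x\xi,N)\supseteq Y(\xi,N)\cap\ker x.
\]
So (\ref{typeI}) also shows that $Z(N)$ is stable under $x$, and hence under $J$. Clearly $Z(M')\subseteq Z(M)$ and $\xi_0\in Z(M)\smallsetminus Z(M')$. We show that $\dim Z(M)/Z(M')\le4t$.

Take $\xi_1,\dots,\xi_q\in Z(M)$, where $q=\lfloor4t\rfloor+1$. Their annihilator $C'$ in $C$ is close. By repeated use of (\ref{typeI}), the $C'$-module $\bigcap_jY(\xi_j,M)$ is of type (I). Let $Y_1$ be minimal among its $C'$-submodules of type (I). The proper submodules of $Y_1$ are of type (II). The image under $f$ of the sum of two of them has dimension at most $8t^{15}\le t^{16}/2$, so this sum is again proper. Thus $Y_1$ has a unique maximal submodule $R$, and
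\[
\dim Y_1/R\ge\dim f(Y_1)-\dim f(R)>t^{16}/4.
\]
Now $\dim\Hom_{C'}(Y_1,X)$ is at most the multiplicity of $Y_1/R$ as a composition factor of $X$, which is less than $4t$. Hence the $q$ homomorphisms $\pi\beta(\xi_j,\cdot):Y_1\to X$ are linearly dependent. So some non-trivial linear combination $\xi$ of the $\xi_j$ satisfies $Y(\xi,M')\supseteq Y_1$, and therefore lies in $Z(M')$, as required.

\smallskip\noindent
\emph{Step 4: conclusion.}

If $V'$ is a $J$-submodule of $V$ and $b\in B$, then $V'+bV'$ is a $J$-submodule, and $(V'+bV')/V'$ is a quotient of $V'$. Since $V$ is simple over $B$, it follows that all composition factors of $V$ over $J$ are isomorphic. They are non-trivial, because a non-zero ideal of $B$ cannot act nilpotently on $V$. So some element of $J$ of rank at most $t^4$ acts non-trivially on each of them, and there are at most $t^4$ factors. Consequently all composition factors of the $J$-modules $V$, $V^*$ and $Z$ have dimension at least $t^{12}$. This contradicts Step 3.
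\end{proof}

\section{Generators for finite simple Lie algebras}\label{main}

Until the end of Section \ref{chain}, $L$ is a central simple Lie algebra over a finite field $k$. We keep the notation of \ref{notation}.

\subsection{Marked subalgebras}

\subsubsection{}
A subspace $F\subseteq L$ is \emph{nil} if all sufficiently long products of elements of $\ad F$ vanish on $L$. For a subalgebra $A$, let $\gtn(A)$ be the intersection of the kernels of the composition factors of the $A$-module $L$. It is a nil ideal of $A$. A \emph{marked subalgebra} is a pair $(A,I)$, where $I\supsetneq\gtn(A)$ is an ideal of $A$ such that $I/\gtn(A)$ is a minimal ideal of $A/\gtn(A)$. We fix such a pair.

A simple $A$-module or $\bar A$-module is \emph{active} if $I$ does not annihilate it. For any module $M$, let $M^+$ be the stable term of the chain $M\supseteq IM\supseteq I(IM)\supseteq\cdots$. The operation $M\mapsto M^+$ commutes with sums of submodules, surjections and extension of scalars.

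An $A$-submodule $U\subseteq L$ is \emph{thin} if $U=E(A)v$, where $0\ne v\in eL$ and $e\in E(A)$ is a primitive idempotent with $W(e)$ active. The only simple quotient of $U$ is then $W(e)$, so $U=U^+$. Conversely, for any submodule $M\subseteq L$, the quotient of $M$ by the sum of its thin submodules has no active composition factor. Hence $M^+$ is the sum of the thin submodules of $M$.

\subsubsection{}\label{schue}
Put $P=L^+$. The second assertion below is a variant of Schue's lemma on root spaces.

\begin{lemma}
For $A$-submodules $U,F\subseteq L$ with $U=U^+$, we have
\begin{equation}\label{plus}
[U,F]\subseteq[U,F]^++[U,F^+].
\end{equation}
Moreover, $L=P+[P,P]$.
\end{lemma}

\begin{proof}
Write $I^jM$ for the result of applying $I$ to $M$ $j$ times. The Leibniz rule gives
\[
[U,F]=[I^jU,F]\subseteq\sum_{a+b=j}I^a[U,I^bF].
\]
For large $j$, each term lies in $[U,F]^+$ or in $[U,F^+]$. This proves (\ref{plus}). In particular $[P,L]\subseteq P+[P,P]$, so $P+[P,P]$ is an ideal of $L$. It is non-zero because $I\not\subseteq\gtn(A)$.
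\end{proof}

\subsubsection{}\label{diagonal}
Some enlargements of $A$ are of no use for our purpose: adjoining a nil ideal, passing from a diagonal subalgebra to a direct product, or extending the field of definition. The following notion covers all three.

Let $Q$ be a Lie algebra over $\bar k$ equipped with a homomorphism $\bar A\to Q$, so that $Q^+$ is defined. We say that $Q$ is \emph{diagonal} if $Q^+$ is a sum (possibly empty) of non-abelian minimal ideals $D$ of $Q$ such that $\bar A$ and $Q$ have the same image in $\gl(D)$. We call these ideals the \emph{components} of $Q$. Their sum is direct, and they are the only minimal ideals of $Q$ contained in $Q^+$. Each is a simple $\bar A$-module, and is active because it is a quotient of $Q^+$.

\begin{lemma}
\begin{enumerate}
\item The algebra $\overline{A/\gtn(A)}$ is diagonal.
\item Quotients of diagonal algebras are diagonal.
\item If $Q/N_1$ and $Q/N_2$ are diagonal, then so is $Q/(N_1\cap N_2)$.
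\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q=\overline{A/\gtn(A)}$. If $I/\gtn(A)$ is abelian, then $Q^+=0$. Otherwise $Q^+=\overline{I/\gtn(A)}$, which is a direct sum of Galois conjugate non-abelian minimal ideals. This proves (1). For (2), observe that a surjection maps each component either to zero or isomorphically onto a minimal ideal.

For (3) we may assume $N_1\cap N_2=0$. Put $Q_j=Q/N_j$, and let $G\supseteq Q^+$ be the preimage of $Q_1^+\oplus Q_2^+$ under the embedding $Q\to Q_1\oplus Q_2$. Then $G$ is a semisimple $Q$-module, that is, a sum of minimal ideals. Each of these maps isomorphically onto a component of $Q_1$ or $Q_2$. So each is non-abelian and active, and $\bar A$ and $Q$ have the same image on it. In particular $G=G^+\subseteq Q^+$.
\end{proof}

\subsubsection{}\label{nilsub}
An \emph{$m$-extension} of $A$ is a subalgebra $A'\subseteq L$ generated by $A$ and at most $m$ thin submodules. We call it \emph{inessential} if $\overline{A'/\gtn(A')}$ is diagonal, and \emph{essential} otherwise.

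\begin{lemma}
If $A'$ is inessential, then every nil $A$-submodule $F\subseteq A'$ is contained in $\gtn(A')$.
\end{lemma}

\begin{proof}
The algebra $Q=\overline{A'/\gtn(A')}$ is the sum of the image of $\bar A$ and the ideal $Q^+$. In each component of $Q$, the vectors annihilated by $F$ form a non-zero $\bar A$-submodule. So $F$ centralises $Q^+$, and $F+\gtn(A')$ is an ideal of $A'$. This ideal acts nilpotently on each composition factor of the $A'$-module $L$, and hence annihilates it.
\end{proof}

\subsection{Essential extensions}

\subsubsection{}\label{four}
The next result is a relative version of Engel's theorem. Its first step adapts the usual normaliser argument \cite[Chapter II]{Jacobson}.

\begin{prop}
If $(A,I)$ is a marked subalgebra and $A\ne L$, then $A$ has an essential $4$-extension.
\end{prop}

\begin{proof}
Suppose that all $4$-extensions are inessential. Throughout the proof, submodules are $A$-submodules of $L$.

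\smallskip\noindent
\emph{Step 1: no thin submodule is nil.}

Let $\Sigma$ be the sum of the nil thin submodules, and suppose $\Sigma\ne0$. Note that $F^+\subseteq\Sigma$ for every nil submodule $F$. Let $U,U',U''$ be thin, with $U$ nil. By Lemma \ref{nilsub}, $U$ lies in the nil ideal $\gtn(\langle A,U,U',U''\rangle)$. Hence
\begin{equation}\label{brackets}
[U',U]\ \text{ and }\ [U'',[U',U]]\ \text{ are nil.}
\end{equation}
It follows that $G=\Sigma+[P,\Sigma]$ satisfies $G^+=\Sigma$ and $[P,G]^+\subseteq\Sigma$. By (\ref{plus}), $[P,G]\subseteq G$. Since $P$ generates $L$, the subspace $G$ is an ideal. So $G=L$ and $P=\Sigma$.

We deduce that every thin submodule is nil. Let $e$ be a primitive idempotent with $W(e)$ active. The vectors $v\in eL$ such that $E(A)v$ is nil form a subspace, by Lemma \ref{nilsub} applied to $2$-extensions. This subspace contains $e\Sigma=eP=eL$.

Now let $N$ be a maximal nil $A$-stable subalgebra of $L$. Define an increasing chain of submodules by
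\[
L_0=N,\qquad L_{j+1}=\{x\in L:[N,x]\subseteq L_j\}.
\]
It reaches $L$ because $N$ is nil. Since $N\ne L$, some thin submodule is not contained in $N$. Choose such a submodule $U\subseteq L_j$ with $j$ as small as possible. Then $j\ge1$ and $L_{j-1}^+\subseteq N$.

We claim that some nil submodule $F_0\not\subseteq N$ normalises $N$. If $[U,N]\subseteq N$, take $F_0=U$. Assume that $[U,N]\not\subseteq N$. For any submodule $F\subseteq N$ we have $[U,F]\subseteq L_{j-1}$, so (\ref{plus}) gives $[U,F]\subseteq N+[U,F^+]$. Let $N^i$ be the last term of the lower central series of $N$ such that $[U,N^i]\not\subseteq N$. There is then a thin $U'\subseteq N^i$ such that $F_0=[U,U']\not\subseteq N$. This submodule is nil by (\ref{brackets}), and
\[
[N,F_0]\subseteq[U,N^{i+1}]+[U',[N,U]]\subseteq N+[U',L_{j-1}].
\]
As $[U',L_{j-1}]\subseteq L_{j-1}$, formula (\ref{plus}) gives
\[
[U',L_{j-1}]\subseteq L_{j-1}^++[U',L_{j-1}^+]\subseteq N.
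\]
This proves the claim.

The submodule $F_0$ preserves the flag $L\supseteq[N,L]\supseteq[N,[N,L]]\supseteq\cdots$ and acts nilpotently on its quotients, on which $N$ acts as zero. So $\langle N,F_0\rangle$ is a nil $A$-stable subalgebra, contradicting the maximality of $N$.

\smallskip\noindent
\emph{Step 2: $\gtn(A')=0$ for every $3$-extension $A'$.}

Let $U$ be thin, and put $F=\gtn(\langle A',U\rangle)$. By Lemma \ref{nilsub}, $\gtn(A')\subseteq F$. By Step 1, $F^+=0$. As $[U,F]\subseteq F$, formula (\ref{plus}) gives $[U,F]=0$. Thus $\gtn(A')$ centralises $P$, which generates $L$, and so $\gtn(A')=0$. In particular $\gtn(A)=0$, and $\bar A'$ itself is diagonal for every $3$-extension $A'$.

\smallskip\noindent
\emph{Step 3: conclusion.}

Let $U,U'$ be thin and $A'=\langle A,U,U'\rangle$. Then $(A')^+$ is an ideal of $A'$, so $[U,U']\subseteq P$. Hence $L=P$ by Lemma \ref{schue}. Each $\bar U$ lies in a sum of components, so $\bar L$ is a sum of active simple $\bar A$-modules. The same then holds for $\bar I$, whence $I=I^+=[I,I]$. Thus $\bar I$ is a direct sum of non-abelian minimal ideals of $\bar A$. These are pairwise non-isomorphic as modules, since their annihilators differ.

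Let $A'$ be a $3$-extension, $D$ a component of $\bar A'$, and $\pr_D:(\bar A')^+\to D$ the projection. We have $\bar I\subseteq(\bar A')^+$, and $x\in\bar I$ acts on $D$ as $\pr_D(x)$ does. Since $D$ is active, $\pr_D$ is non-zero on $\bar I$. So $D$ is isomorphic to a summand of $\bar I$, and
\begin{equation}\label{schur}
\Hom_{\bar A}(\bar I,D)=\bar k\cdot\pr_D|_{\bar I}.
\end{equation}
It follows that $L$ is a direct sum of copies of the simple $A$-module $I$. Hence $E(A)$ is a simple algebra, and we can write $1=\sum_ju_j(\ad x_j)u_j'$ with $u_j,u_j'\in E(A)$ and $x_j\in I$.

Let $\phi:I\to L$ be a non-zero homomorphism of $A$-modules; its image is thin. Put
\[
c=\sum_ju_j(\ad\phi(x_j))u_j'\in\End_k(L).
\]
Given thin $U,U'$, let $A'=\langle A,\phi(I),U,U'\rangle$. For each component $D$ of $\bar A'$, (\ref{schur}) provides a scalar $c_D$ such that $\pr_D\circ\,\phi=c_D\pr_D$ on $\bar I$. Then $c$ acts on $D$ as multiplication by $c_D$. Consequently $c|_I=\phi$, and $c[u,u']=[cu,u']$ for $u\in U$ and $u'\in U'$. Since the thin submodules span $L$, the map $c$ lies in the centroid of $L$, which is $k$. Thus $\phi(I)=I$ for every $\phi\neq0$. So $L=I\subseteq A$, a contradiction.
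\end{proof}

\subsubsection{}\label{growth}
For a suitable marking of the extension, every adjoined submodule is visible in every active constituent.

\begin{cor}
Let $(A,I)$ be a marked subalgebra with $A\ne L$. There are thin submodules $U_a=E(A)v_a$, with associated idempotents $e_a$ $(1\le a\le m$, where $1\le m\le4)$, and a marked subalgebra $(A',I')$ with $A'=\langle A,U_1,\dots,U_m\rangle\ne A$, having the following property. For every constituent $Y$ of $A'$ with $I'Y\ne0$,
\[
\dim\rho_Y(\bar A')\ge\dim\rho_Y(\bar A)+\sum_{a=1}^md(e_a),
\]
and some constituent of $e_1$ is a composition factor of the $\bar A$-module $\gl(Y)$.
\end{cor}

\begin{proof}
Take an essential $m$-extension $A'$ with $m$ minimal. Then $1\le m\le4$ and $A'\ne A$, by Proposition \ref{four} and Lemma \ref{diagonal}(1). Let $K$ be the intersection of the kernels of those composition factors $W$ of the $A'$-module $L$ for which $\overline{\rho_W(A')}$ is diagonal; put $K=A'$ if there are none. By Lemma \ref{diagonal}(3), $\overline{A'/K}$ is diagonal, so $K\supsetneq\gtn(A')$. Choose $I'\subseteq K$ such that $(A',I')$ is marked.

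Let $Y$ be a constituent of $A'$ with $I'Y\ne0$. It is a summand of $\bar W$ for a composition factor $W$ such that $\overline{\rho_W(A')}$ is not diagonal. The summands of $\bar W$ are Galois conjugate, and diagonality is preserved by Galois conjugation. So, by Lemma \ref{diagonal}(3), $\rho_Y(\bar A')$ is not diagonal.

Fix $a$, and let $A''$ be generated by $A$ and the $U_b$ with $b\ne a$. Suppose that $\rho_Y(\bar U_a)\subseteq\rho_Y(\bar A'')$. Then $\rho_Y(\bar A')=\rho_Y(\bar A'')$, so $Y$ is a constituent of $A''$ and is annihilated by $\gtn(A'')$. But $A''$ is inessential, so $\rho_Y(\bar A')$ is diagonal by Lemma \ref{diagonal}(2), a contradiction.

Now let $B_a$ be the subalgebra of $\gl(Y)$ generated by the images of $\bar A,\bar U_1,\dots,\bar U_a$, for $0\le a\le m$. We have shown that the image of $\bar U_a$ in the $\bar A$-module $B_a/B_{a-1}$ is non-zero. This image is generated by a vector fixed by $e_a$, so it has a constituent of $e_a$ as a quotient. Both assertions follow.
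\end{proof}

\subsection{The central simple case}\label{chain}

\subsubsection{}
By Engel's theorem there is an $x_0\in L$ such that $\ad x_0$ is not nilpotent. Put $A_0=I_0=kx_0$. Applying Corollary \ref{growth} repeatedly, we obtain marked subalgebras $(A_h,I_h)$ with
\[
A_0\subset A_1\subset\cdots\subset A_r=L.
\]
Here $A_{h+1}$ is generated by $A_h$ and elements $v_{h,a}\in e_{h,a}L$, for $1\le a\le m_h\le4$. Each $e_{h,a}$ is a primitive idempotent of $E(A_h)$ whose constituents are active with respect to $I_h$. Set
\[
d_{h,a}=d(e_{h,a}),\qquad s_0=1,\qquad s_{h+1}=s_h+\sum_ad_{h,a}.
\]

\subsubsection{}\label{size}
The numbers $s_h$ bound the size of $A_h$ from below on all its active constituents at once.

\begin{lemma}
If $Y$ is a constituent of $A_h$ with $I_hY\ne0$, then $\dim\rho_Y(\bar A_h)\ge s_h$. Consequently,
\begin{equation}\label{sqrt}
d_{h,a}\ge\sqrt{s_h}\qquad\text{and}\qquad\sqrt{s_{h+1}}\ge\sqrt{s_h}+\tfrac13.
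\end{equation}
\end{lemma}

\begin{proof}
The first assertion is clear for $h=0$. Let $Y$ be a constituent of $A_{h+1}$ with $I_{h+1}Y\ne0$. By Corollary \ref{growth}, $I_h$ does not act nilpotently on $\gl(Y)$, and hence not on $Y$. So $Y$ has a composition factor over $\bar A_h$ which is not annihilated by $I_h$. By induction $\dim\rho_Y(\bar A_h)\ge s_h$, and the corollary gives $\dim\rho_Y(\bar A_{h+1})\ge s_{h+1}$.

Applied to a constituent of $e_{h,a}$, this gives $d_{h,a}^2\ge s_h$. Therefore $s_{h+1}\ge s_h+\sqrt{s_h}\ge(\sqrt{s_h}+\frac13)^2$.
\end{proof}

\subsubsection{}\label{cases}
Put $\theta=17/33$ and $S=2^{231}$, so that $S^\theta=2^{119}$. Call an index $h<r$ \emph{late} if $h\ge1$ and $s_{h-1}\ge S$, and \emph{early} otherwise.

\begin{lemma}
If $h$ is late and $1\le a\le m_h$, then at least one of the following holds:
\begin{itemize}
\item[(i)] $d_{h,a}>s_{h-1}^\theta$;
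\item[(ii)] $d_{h-1,1}>s_{h-1}^\theta$;
\item[(iii)] every constituent of $e_{h,a}$ is reducible over $\bar A_{h-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that all three fail, and put $n=s_{h-1}^\theta\ge2^{119}$. Let $V$ be a constituent of $e_{h,a}$ on which $B=\rho_V(\bar A_{h-1})$ is irreducible. By Corollary \ref{growth}, some constituent $X$ of $e_{h-1,1}$ is a composition factor of the $B$-module $\gl(V)$. Both $V$ and $X$ have dimension at most $n$, while $\dim\rho_X(B)\ge s_{h-1}=n^{33/17}$ by Lemma \ref{size}. This contradicts Proposition \ref{rigidity}.
\end{proof}

\subsubsection{}\label{central}
It remains to add up the ranks.

\begin{thm}
A central simple Lie algebra over a finite field is generated by at most $287$ elements.
\end{thm}

\begin{proof}
By Proposition \ref{criterion}, it suffices to verify (\ref{load}) with $d=286$. Fix $i<r$ and a constituent $W$ of $A_i$. For $h\le i$ put $c_{h,a}=\rk(e_{h,a}|W)/\dim W$. By (\ref{rankbound}) and (\ref{sqrt}),
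\[
c_{h,a}\le1/d_{h,a}\le s_h^{-1/2}\le3/(h+3).
\]

\smallskip\noindent
\emph{Early indices.} Put $y_h=m_hs_h^{-1/2}\le4$. Then $\sum_ac_{h,a}\le y_h$ and $s_{h+1}\ge s_h(1+y_h)$. Since $y\le\ln(1+y)+y^2/2$ for $y\ge0$, the indices with $s_{h+1}<S$ contribute at most
\[
\ln S+\sum_{h\ge0}\frac{72}{(h+3)^2}<161+29.
\]
There are at most two other early indices, and they contribute at most $8$. The total is less than $198$.

\smallskip\noindent
\emph{Late pairs $(h,a)$ satisfying} (i). Here $c_{h,a}\le s_{h-1}^{-\theta}$. By (\ref{sqrt}),
\[
\sum_{h\ \mathrm{late}}s_{h-1}^{-\theta}\le S^{-\theta}+3\int_{\sqrt S}^\infty x^{-34/33}\,dx=2^{-119}+99\cdot2^{-7/2}<9.
\]
So these pairs contribute less than $4\cdot9=36$.

\smallskip\noindent
\emph{Late pairs satisfying} (ii). Writing $s=s_{h-1}$, we have $s_h\ge s+s^\theta$ and
\[
c_{h,a}\le s^{-1/2}\le2^{67/66}\int_s^{s+s^\theta}x^{-67/66}\,dx.
\]
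For distinct $h$ these intervals of integration have disjoint interiors, and they lie in $[S,\infty)$. So these pairs contribute at most $4\cdot2^{67/66}\cdot66\cdot2^{-7/2}<48$.

\smallskip\noindent
\emph{Late pairs satisfying} (iii). Let $\ell_h$ be the composition length of $W$ over $\bar A_h$, so that $\dim W\ge\ell_0\ge\cdots\ge\ell_i$. The rank of $e_{h,a}$ on $W$ counts certain composition factors over $\bar A_h$, each of which is reducible over $\bar A_{h-1}$. Hence
\[
\rk(e_{h,a}|W)\le\ell_{h-1}-\ell_h.
\]
The sum telescopes, and these pairs contribute at most $4$.

\smallskip
By Lemma \ref{cases} all pairs have been counted, and so $\sum c_{h,a}\le198+36+48+4=286$.
\end{proof}

\subsection{Other ground fields and consequences}

\subsubsection{}\label{general}
The theorem of the introduction is the second part of the next statement.

\begin{thm}
Let $L$ be a simple Lie algebra over a field $k$.
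\begin{enumerate}
\item If $L$ is central simple, then it is generated by at most $287$ elements.
\item If $k$ is perfect, then $L$ is generated by at most $288$ elements.
\end{enumerate}
\end{thm}

\begin{proof}
A simple Lie algebra over $\overline{\FF}_p$ comes from a central simple algebra over a finite field. So (1) holds over finite fields and over $\overline{\FF}_p$, by Theorem \ref{central}. For each fixed dimension, (1) is a first-order statement about $k$, so by the Lefschetz principle it holds over all algebraically closed fields. For an arbitrary infinite field we argue as in \cite{Bois1}: the generating tuples form a non-empty Zariski open subset of $\bar L^{287}$, which meets the dense subset $L^{287}$.

For (2), let $F$ be the centroid of $L$. It is a field extension of $k$ of finite degree $f$, and $F=k(\zeta)$ for some $\zeta$ since $k$ is perfect. By (1), $L$ is generated over $F$ by elements $x_1,\dots,x_{287}$, where $x_1\ne0$. Let $R$ be the $k$-subalgebra they generate, and $J$ the ideal of $R$ generated by $x_1$. Then $FJ$ is a non-zero ideal of $L$, so $FJ=L$. Since $L$ is perfect, the $f$-th term $J^f$ of the lower central series also satisfies $FJ^f=L$. The $k$-subalgebra $\langle R,\zeta x_1\rangle$ contains $J$ and $\zeta J$, and hence $\zeta^jJ^f$ for $0\le j\le f$. It is therefore $L$.
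\end{proof}

A finite simple Lie ring is a simple Lie algebra over some prime field $\FF_p$, so it is covered by (2).

\subsubsection{\bf Remark}
Some hypothesis on $k$ or on the centroid is necessary. Let $p$ be odd, $F=\FF_p(t_1,\dots,t_m)$ and $k=F^p$, and regard $L=\mathfrak{sl}_2(F)$ as a simple Lie algebra over $k$. Then $\dim_kL=3p^m$, and the derivations of $F$ give a space of derivations of $L$ of dimension $mp^m$. A derivation is determined by its values on generators, so $L$ needs at least $m/3$ generators.

\subsubsection{}
Over infinite fields of characteristic other than $2$ and $3$, Bergman and Nahlus \cite{BN} deduced from Bois's theorem that every element of a simple Lie algebra is a sum of two brackets. Their argument now gives a bound over all fields.

\begin{cor}
\begin{enumerate}
\item Every simple Lie algebra $L$ over any field contains elements $x_1,\dots,x_{287}$ such that $L=\sum_i[x_i,L]$.
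\item Up to isomorphism, there are at most $q^{288n^2}$ simple Lie algebras of dimension $n$ over $\FF_q$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), let the $x_i$ generate $L$ over its centroid. The elements $x$ such that $[x,L]\subseteq\sum_i[x_i,L]$ form a subalgebra over the centroid, and it contains the $x_i$. Hence $L=[L,L]=\sum_i[x_i,L]$.

For (2), choose a basis whose first $\min(n,288)$ vectors generate the algebra. The matrices of their adjoint maps determine the bracket. Indeed, given two Lie brackets on one vector space, the elements whose two adjoint maps coincide form a subalgebra for both.
\end{proof}

\end{document}
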